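\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem 4.3}
\newtheorem*{thmB}{Theorem 5.2}
\newtheorem*{thmC}{Theorem 6.5}
\def\Proof{\medskip\noindent{\bf Proof: }}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\SS{\mathbb{S}}
\def\Go{\mathcal{G}}
\def\Fo{\mathcal{F}}
\def\No{\mathcal{N}}
\def\Ro{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
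\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Nilpotent K--theory and Carlsson's conjecture]
{Nilpotent K--theory and Carlsson's Completion Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classifying space for commutativity $B_{com}G$ is the first term of a
filtration of $BG$ by spaces $B(q,G)$, built from nilpotent subgroups of class
less than $q$. We compute the associated K--theory spectra after localization
at any chromatic height, for all $q$ and for every permutative groupoid of
compact Lie groups. The commutative theory consists of continuous functions on
the $p$--adic integers, and every later term agrees with ordinary K--theory.
In particular $B(3,U)\to BU$ is a $v_1$--periodic equivalence, and we determine
periodic nilpotent complex K--theory integrally. We then study representations
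of the free pro--$p$ groups which appear at the end of the filtration, and show
that Carlsson's conjecture on the algebraic K--theory of fields is false at
every prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact Lie group and let $q\ge 2$. The $n$--tuples in $G$ which
generate a nilpotent group of class less than $q$ form a simplicial subspace
of the bar construction. Its realization $B(q,G)$ was introduced in
\cite{ACT}, and as $q$ grows one obtains a filtration
\[
B_{com}G=B(2,G)\subset B(3,G)\subset B(4,G)\subset\cdots\subset BG .
\]
Adem and G\'omez \cite{AG} studied the first term, used $\Z\times B_{com}U$ to
define commutative K--theory, and raised the problem of finding its homotopy
type. In \cite{AGLT} it was shown that every $B(q,U)$ is an infinite loop
space, so that there is a \textsl{$q$--nilpotent} K--theory for each $q$, and
similar filtrations were constructed for real K--theory, algebraic K--theory
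and the sphere spectrum. Gritschacher \cite{Gr} identified the commutative
complex theory in terms of $ku\wedge\C P^\infty$, and the real case is treated
in \cite{GH}. As far as we know, none of the theories with $q\ge 3$ has been
identified. In this paper we compute all of them up to periodic equivalence.

Suppose that $G_0,G_1,G_2,\dots$ are compact Lie groups with a block sum
operation making them into a permutative groupoid. Examples are $U(d)$,
$O(d)$, $Sp(d)$, $\Sigma_d$ and the general linear groups of a finite field.
Let $K$ be the associated spectrum, and let $K_q$ be the spectrum obtained by
group completing $\bigsqcup_d B(q,G_d)_{hG_d}$, where $G_d$ acts by
conjugation. There are two maps $\ev_0,\ev_1:K_q\to K$. For $G=U$, $O$ or $Sp$
the fiber of $\ev_0$ has $B(q,G)$ as its infinite loop space, and on this fiber
$\ev_1$ is the inclusion into $BG$. Fix a prime $p$ and a height $h\ge1$, and
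let $L$ denote localization at the telescope $T(h)$.

\begin{thmA}
For $3\le q\le\infty$ the map $(\ev_0,\ev_1):LK_q\to LK\times LK$ is an
equivalence. For $q=2$ there is an equivalence $LK_2\simeq C(\Z_p,LK)$, the
spectrum of continuous $LK$--valued functions on $\Z_p$.
\end{thmA}

Thus the filtration collapses at its second term, at all primes and all
heights. For instance $B(3,U)\to BU$ and $B(3,O)\to BO$ are isomorphisms on
$v_1$--periodic homotopy groups, and permutation groups of nilpotency class two
recover the $T(h)$--local sphere for every $h$. The sets $\Z_p$ and $\{0,1\}$
which index the two answers are the sets of exponents $j$ for which
$(xy)^j=x^jy^j$ holds in all $p$--groups of class less than $q$.

Rationally the behavior is the opposite one: all the $K_q$ agree with $K_2$
(Corollary \ref{reduction}). For the unitary groups the two results can be
assembled. Let $\beta$ denote the Bott class.

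\begin{thmB}
For the unitary groups and $3\le q\le\infty$,
\[
\pi_*K_q[\beta^{-1}]\cong
\{f\in\Q[x]~|~f(0),f(1)\in\Z\}\otimes\Z[\beta^{\pm1}].
\]
For a finite pointed CW--complex $X$ there is an isomorphism
\[
\colim_{j}\,[\Sigma^{2j}X,B(q,U)]\cong
\tilde K^0(X)\oplus\big(\tilde K^0(X)\otimes x(x-1)\Q[x]\big).
\]
\end{thmB}

For $q=2$ the corresponding ring consists of the polynomials which are integral
at every integer \cite{Gr}. It is necessary to invert $\beta$ (Example
\ref{torsion}), and we do not determine the $\beta$--torsion.

One might hope to dispense with the localization in the limit $q=\infty$. There
the simplicial levels are the representation spectra of free pro--$p$ groups,
and a conjecture of Carlsson \cite{Ca1,Ca2} predicts their derived completions.
It states that if a field $E$ contains an algebraically closed subfield $k$ and
has absolute Galois group $G_E$, then for $p\ne\operatorname{char}k$ the
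assembly map $K(\Rep_kG_E)\to K(E)$ identifies the derived completion of the
source with the $p$--completion of the target. Carlsson proved this for abelian
$G_E$ \cite{Ca2}. It fails in the case relevant here.

\begin{thmC}
For every prime $p$ there is a field $E\supset\C$, whose absolute Galois group
is free pro--$p$ of rank two, for which Carlsson's conjecture is false at $p$.
\end{thmC}

A proof of the conjecture for pro--$p$ Galois groups was proposed in \cite{CJ},
and Theorem 6.5 is incompatible with it. Our obstruction is an explicit class
in $\Tor_2$ over the representation ring. It arises because the Heisenberg
representation can be induced from two different subgroups.

The proof of Theorem 4.3 has two parts. We first replace nilpotent subgroups by
finite $p$--groups. This extends to all $q$ a reduction made for commuting
elements by Okay and Williams \cite{OW}, and like \cite{AG} it uses a poset of
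intersections of maximal subgroups. We then compute a colimit of
$T(h)$--local commutative rings by means of Tate vanishing \cite{Ku} and the
Eilenberg--Moore theorem of \cite{HL,BCSY}. Cocycles of cosimplicial groups
were applied to spaces of homomorphisms in \cite{Vi}. The idea of studying a
completed representation ring through continuous families of representations is
due to Carlsson and Lawson \cite{La2}.

\medskip

The contents are as follows. The spectra $K_q$ are defined in \S2. In \S3 we
study the nilpotent subgroups of a compact Lie group, \S4 contains the
computation of $LK_q$, and in \S5 we specialize to $U$, $O$ and $Sp$. Free
pro--$p$ groups and Carlsson's conjecture are the subject of \S6, which can be
read independently.

\section{Definitions and basic properties of the spectra $K_q$}

Let $F_n$ be the free group on $x_1,\dots,x_n$. These groups form a
cosimplicial group $F_\bullet$ for which $\Hom(F_\bullet,G)$ is the bar
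construction of $G$. In particular $F_0=1$, and the three cofaces $F_1\to F_2$
are
\[
d^0x_1=x_2,\qquad d^1x_1=x_1x_2,\qquad d^2x_1=x_1 .
\]
Fix $q\ge2$ and let $\Lambda_n$ be the largest quotient of $F_n$ which is
nilpotent of class less than $q$. By definition
$B(q,G)=|\Hom(\Lambda_\bullet,G)|$. For a compact Lie group $G$ the
degeneracies are inclusions of compact semialgebraic sets, so this realization
is a homotopy colimit. All limits and colimits below are homotopy limits and
colimits.

\begin{definition}
A \textsl{compact permutative groupoid} $\Go$ is a topological permutative
groupoid with objects $0,1,2,\dots$ under addition, whose only morphisms are
automorphisms, and in which the automorphism group $G_d$ of $d$ is a compact
Lie group.
\end{definition}

For a finitely generated group $\Gamma$, the homomorphisms $\Gamma\to G_d$ and
the conjugations between them form a topological permutative groupoid with
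classifying space $\bigsqcup_d\Hom(\Gamma,G_d)_{hG_d}$. We write $K(\Gamma)$
for its connective spectrum and put $K=K(1)$. For the unitary groups
$K(\Gamma)$ is Carlsson's deformation K--theory. A representation gives a
family of objects of $\Go$ over $B\Gamma$, and this defines a map to the
function spectrum
\[
\alpha:K(\Gamma)\to K^{B\Gamma},
\]
which is natural in $\Gamma$.

\begin{definition}
The \textsl{$q$--nilpotent K--theory spectrum} of $\Go$ is
$K_q=|K(\Lambda_\bullet)|$. We also set $K_\infty=\colim_qK_q$.
\end{definition}

Group completion preserves colimits, so $K_q$ is the spectrum of the
$E_\infty$--space $\bigsqcup_dB(q,G_d)_{hG_d}$.

For a cosimplicial group $P_\bullet$ with $P_0=1$, let
\[
Z(P_\bullet)=\{z\in P_1~|~d^1z=d^2z\cdot d^0z\}
\]
be its set of $1$--cocycles.

\begin{lemma}\label{tot}
If $P_0=1$ then $\Tot BP_\bullet$ is equivalent to the discrete set
$Z(P_\bullet)$.
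\end{lemma}

\Proof The limit of a cosimplicial groupoid is its groupoid of descent data.
Here the objects are the $1$--cocycles and the morphisms are given by elements
of $P_0$. \qed

\medskip

Each $z\in Z(\Lambda_\bullet)$ therefore gives a map
\[
\ev_z:K_q\stackrel{\alpha}{\longrightarrow}|K^{B\Lambda_\bullet}|\to K .
\]
An element $j\in\Z=\Lambda_1$ is a cocycle exactly when
$(x_1x_2)^j=x_1^jx_2^j$ in $\Lambda_2$. This holds for $j=0,1$, and for all $j$
if $q=2$. The corresponding point of $\Tot B\Lambda_\bullet$ consists of the
simplices $(x_1^j,\dots,x_n^j)$. Hence $\ev_0$ is induced by the projections
$B(q,G_d)_{hG_d}\to BG_d$, and on the fiber $B(q,G_d)$ the map $\ev_j$ is
induced by $(g_1,\dots,g_n)\mapsto(g_1^j,\dots,g_n^j)$. The inclusion of
simplicial degree zero is a section of each $\ev_j$. Let $b_q$ be the fiber of
$\ev_0$, so that $K_q\simeq K\vee b_q$.

\begin{proposition}\label{loop}
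Suppose that $G_d$ is $U(d)$, $O(d)$ or $Sp(d)$, and let $G=\colim_dG_d$. Then
$\Omega^\infty b_q\simeq B(q,G)$, and $\ev_1$ corresponds to the inclusion
$B(q,G)\to BG$.
\end{proposition}

\Proof The group completion map $\Z\times B(q,G)_{hG}\to\Omega^\infty K_q$ is
acyclic \cite{RW}. The group $\pi_1B(q,G)$ is generated by $\pi_0G$, so
$\pi_1(B(q,G)_{hG})$ has order at most four. It has no nontrivial perfect
subgroup, and hence the map is an equivalence. Now take fibers over
$\Z\times BG$. \qed

\section{The poset of nilpotent subgroups in a compact Lie group}

In this section $G$ is a compact Lie group, $p$ is a prime and $q$ is finite.
Let $P_{n,k}$ be the quotient of $\Lambda_n$ by the subgroup generated by all
$p^k$--th powers. It is a finite $p$--group, and $P_{\bullet,k}$ is a
cosimplicial group. We will compare $B(q,G)$ with
\[
B(q,G)_p:=\colim_k|\Hom(P_{\bullet,k},G)| .
\]

Suppose that $N$ is a nilpotent compact Lie group. Its identity component $N_0$
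is a torus, on whose Lie algebra the finite group $\pi_0N$ acts unipotently and
hence trivially. So $N_0$ is central. Like every finite extension of a torus,
$N$ can be written as $N_0A$ with $A$ finite. Let $N_p$ be the subgroup of
elements of $p$--power order in $N$, with the discrete topology.

\begin{lemma}\label{onegroup}
The map $BN_p\to BN$ is an isomorphism on mod $p$ homology. If $m$ is a
positive multiple of $|\pi_0N|$, then $g\mapsto g^m$ is a homomorphism
$N\to N_0$, and the induced self--map of $BN$ is an isomorphism on rational
homology.
\end{lemma}

\Proof Write $A=A_p\times A'$ with $A'$ of order prime to $p$, and let
$N'=N_0A_p$. Since $A'$ centralizes $N'$, the map $BN'\to BN$ is a mod $p$
homology isomorphism. The groups $N_p$ and $N'$ are extensions of the same
finite group by $(\Z/p^\infty)^s$ and $(S^1)^s$ respectively, and
$B\Z/p^\infty\to BS^1$ is a mod $p$ homology isomorphism. This proves the first
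claim.

The transfer to a central subgroup of index $e$ is the $e$--th power map, so
$g\mapsto g^m$ is a homomorphism into $N_0$. Both $BN_0\to BN$ and the $m$--th
power map of $BN_0$ are rational homology isomorphisms. \qed

\medskip

Every subgroup of $G$ of class less than $q$ lies in a maximal such subgroup,
and the maximal ones are closed. Let $\No$ be the poset of all intersections of
nonempty families of these maximal subgroups.

\begin{proposition}\label{finite}
The poset $\No$ contains only finitely many conjugacy classes.
\end{proposition}

\Proof Embed $G$ in a unitary group. By Jordan's theorem there is a bound on
the number of generators of its finite subgroups. Hence there is an $r$ such
that every closed nilpotent subgroup $N=N_0A$ of $G$ is topologically generated
by $r$ elements. For $g\in\Hom(\Lambda_r,G)$ put
\[
M_g=\{y\in G~|~(g,y)\in\Hom(\Lambda_{r+1},G)\}.
\]
If $g$ topologically generates a maximal subgroup $M$ of class less than $q$,
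then $M=M_g$. Conversely, if $M_g$ is a subgroup of class less than $q$, then
it is maximal. The latter condition on $g$ is semialgebraic.

Each $M_g$ is cut out by commutator equations, whose degrees in the real matrix
entries of $y$ are bounded independently of $g$. These equations lie in a
vector space of finite dimension $s$, so any intersection of sets $M_g$ is an
intersection of $s$ of them. Thus $\No$ is a semialgebraic family of subgroups.

Conjugacy is a semialgebraic equivalence relation on the parameter space, and
so it has a semialgebraic set of representatives \cite[Ch.~6]{vdD}. A compact
Lie group has only countably many conjugacy classes of closed subgroups
\cite{Pa}, and a countable semialgebraic set is finite. \qed

\begin{theorem}\label{spaces}
For any compact Lie group $G$, the map $B(q,G)_p\to B(q,G)$ is an isomorphism
on mod $p$ homology, and the inclusion $B_{com}G\to B(q,G)$ is an isomorphism
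on rational homology.
\end{theorem}

\Proof Consider a compact Lie group $H$ and a collection $\Fo$ of closed
subgroups of class less than $q$. Assume that $\Fo$ is closed under conjugation
and intersection and has finitely many conjugacy classes. Let
\[
X(\Fo)=\bigcup_{N\in\Fo}BN\subset B(q,H),
\]
and let $X_p(\Fo)\subset B(q,H)_p$ be the subspace formed by the tuples which
lie in some member of $\Fo$. If $m$ is a common multiple of the numbers
$|\pi_0N|$, then by Lemma \ref{onegroup} the $m$--th power map is a simplicial
self--map $\phi^m$ of $X(\Fo)$. We claim that $X_p(\Fo)\to X(\Fo)$ is a mod $p$
homology isomorphism and that $\phi^m$ is a rational homology isomorphism.

We use induction on the maximal length of a chain in $\Fo$, and then on the
number of conjugacy classes. There is nothing to prove if $\Fo$ is empty.
Choose a maximal $N\in\Fo$, with normalizer $H'$. Let $\Fo'$ be obtained from
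$\Fo$ by removing the conjugates of $N$, and let $\Fo''$ consist of the members
of $\Fo$ properly contained in $N$. The collection $\Fo''$ has finitely many
$H'$--conjugacy classes by \cite[II.5.7]{Br}. So the inductive hypothesis
applies to $(H,\Fo')$ and to $(H',\Fo'')$.

A tuple which lies in a conjugate of $N$ and in a second member of $\Fo$ lies
in their intersection, which belongs to $\Fo'$. Therefore
\[
\begin{CD}
H\times_{H'}X(\Fo'')@>>>H\times_{H'}BN\\
@VVV @VVV\\
X(\Fo')@>>>X(\Fo)
\end{CD}
\]
is a pushout of compact spaces in each simplicial degree. The horizontal maps
are inclusions of semialgebraic sets, so it is a homotopy pushout.

There is a similar square for $X_p$, with $BN_p$ in place of $BN$. Indeed, for
a finite group $P$ the space $\Hom(P,H)$ is a finite union of orbits and
$\Hom(P,N)$ is a finite set, so for each $k$ and each simplicial degree the
horizontal maps are inclusions of open and closed subspaces. The two upper
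corners of these squares are fiber bundles over $H/H'$. The claim now follows
from Lemma \ref{onegroup}, the Serre spectral sequence and the Mayer--Vietoris
sequence.

By Proposition \ref{finite} we can take $\Fo=\No$, which gives the first
assertion. For the second, choose $m$ to be suitable both for $q$ and for $2$.
Then $\phi^m$ maps $B(q,G)$ into $B_{com}G$, and both of its composites with
the inclusion are rational homology isomorphisms. \qed

\begin{corollary}\label{reduction}
For any compact permutative groupoid, the map
\[
\colim_k|K(P_{\bullet,k})|\to K_q
\]
is an equivalence mod $p$, and $K_2\to K_q$ is a rational equivalence.
\end{corollary}

\Proof Take $G=G_d$ in Theorem \ref{spaces} and pass to homotopy orbits. A map
of $E_\infty$--spaces which is a homology isomorphism with field coefficients
remains so after iterating the bar construction. It therefore induces a
homology isomorphism of the associated connective spectra. \qed

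\section{The periodic homotopy type of $K_q$}

Fix a prime $p$ and a height $h\ge1$. Let $L$ be localization at $T(h)$ and let
$\SS$ denote the $T(h)$--local sphere. In this section colimits and smash
products $\otimes$ of local spectra are formed in the local category. We use
two known results, in which $P$ is a finite $p$--group.

\begin{enumerate}
\item[(T1)] For a local spectrum $X$ with an action of $P$, the norm
$L(X_{hP})\to X^{hP}$ is an equivalence \cite{Ku}. In particular
$X^{BP}\simeq X\otimes\SS^{BP}$ for every local spectrum $X$.
\item[(T2)] The Eilenberg--Moore map $\SS\otimes_{\SS^{BP}}\SS\to\SS^P$ is an
equivalence. This is part of the theorem that $BP$ is affine for
$T(h)$--local spectra \cite{BCSY}. The $K(h)$--local version is in \cite{HL}.
\end{enumerate}

Let $P_\bullet$ be a cosimplicial finite $p$--group with $P_0=1$, and write
$Z=Z(P_\bullet)$.

\begin{proposition}\label{borel}
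For every local spectrum $X$, evaluation at the cocycles gives an equivalence
$|X^{BP_\bullet}|\to X^Z$.
\end{proposition}

\Proof By (T1) we may take $X=\SS$. Geometric realizations of commutative
algebras are computed on underlying spectra. So it is enough to compare maps of
commutative algebras into an arbitrary local commutative algebra $B$. For a
space $T$ put $Y(T)=\Map_{\rm CAlg}(\SS^T,B)$. We must show that
$Y(Z)\to\Tot Y(BP_\bullet)$ is an equivalence.

If $T$ is a finite set, then $Y(T)$ is the discrete set $T(B)$ of
decompositions of $1\in\pi_0B$ into orthogonal idempotents indexed by $T$.
These are the locally constant functions $\operatorname{Spec}\pi_0B\to T$, so
the functor $T\mapsto T(B)$ preserves finite limits.

By (T2), the functor $Y$ takes the \v Cech nerve of $*\to BP_n$ to the
\v Cech nerve of $*\to Y(BP_n)$. Hence the component of the base point in
$Y(BP_n)$ is the classifying space of the discrete group $P_n(B)$, naturally in
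$n$. Since $Y(BP_0)$ is contractible, the other components do not contribute to
the totalization. Lemma \ref{tot} now gives
\[
\Tot Y(BP_\bullet)\simeq Z(P_\bullet(B))=Z(B)=Y(Z).
\]
The composite of this equivalence with $Y(Z)\to\Tot Y(BP_\bullet)$ is the
identity on constant functions. Any function becomes constant on the factors of
a finite product decomposition of $B$, so the composite is the identity. \qed

\medskip

For a single finite $p$--group $P$ the map $LK(P)\to(LK)^{BP}$ need not be an
equivalence; it fails to be one for the symmetric groups. The difference
disappears on geometric realization.

\begin{proposition}\label{genuine}
For any compact permutative groupoid, $\alpha$ induces an equivalence
$|LK(P_\bullet)|\to|(LK)^{BP_\bullet}|$.
\end{proposition}

\Proof Let $A(P)$ be the K--theory spectrum of finite $P$--sets. It is a
commutative ring spectrum, and $K(P)$ is a module over it through the pairing
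$(S,V)\mapsto\bigoplus_{s\in S}V$. This structure is natural for all
homomorphisms of finite groups and is compatible with $\alpha$.

For a fixed $P$ we use the following description from equivariant infinite loop
space theory \cite{Sh,GM,BGS}. There is a genuine $P$--spectrum $\mathbf K$,
whose underlying spectrum is $K$ with the trivial action, such that
$K(P)=\mathbf K^P$ and $\alpha$ is the map from fixed points to homotopy fixed
points. For finite sets $\mathbf K$ is the equivariant sphere, and the module
structure above is the canonical action of its fixed points.

For any genuine $P$--spectrum $X$ there is a cofiber sequence
$X_{hP}\to X^P\to(\tilde EP\wedge X)^P$, and the composite
$X_{hP}\to X^P\to X^{hP}$ is the norm. So (T1) gives an equivalence
\[
L(X^P)\stackrel{\simeq}{\longrightarrow}
(LX)^{hP}\times L\big((\tilde EP\wedge X)^P\big).
\]
For the sphere this is a decomposition of commutative rings, and for
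$\mathbf K$ it is a compatible decomposition of modules. Thus
$LA(P)\to\SS^{BP}$ is the localization at an idempotent, and
\[
(LK)^{BP}\simeq LK(P)\otimes_{LA(P)}\SS^{BP}.
\]
The map giving this last equivalence is natural in $P$. Since realization
commutes with relative smash products, it remains to prove that
$|LA(P_\bullet)|\to|\SS^{BP_\bullet}|$ is an equivalence.

Let $B$ be a local commutative algebra. Then
\[
\Map_{\rm CAlg}(\SS^{BP_n},B)\to\Map_{\rm CAlg}(LA(P_n),B)
\]
is the inclusion of a union of components. For $n=0$ it is an equivalence, as
$A(1)$ is the sphere spectrum. The totalization of a cosimplicial space involves
only the components which are reached from degree zero, so the two
totalizations agree. \qed

\medskip

For a local spectrum $X$ we write $C(\Z_p,X)=\colim_kX^{\Z/p^k}$.

\begin{theorem}\label{main}
Suppose that $\Go$ is a compact permutative groupoid. For $3\le q\le\infty$ the
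map $(\ev_0,\ev_1):LK_q\to LK\times LK$ is an equivalence. For $q=2$ there is
an equivalence $LK_2\simeq C(\Z_p,LK)$, under which $\ev_j$ is evaluation at
$j$.
\end{theorem}

\Proof The case $q=\infty$ follows from the others by taking a colimit, so let
$q$ be finite. An equivalence mod $p$ is a $T(h)$--equivalence. Therefore
Corollary \ref{reduction} and Propositions \ref{genuine} and \ref{borel} give
\[
LK_q\simeq\colim_k|LK(P_{\bullet,k})|\simeq\colim_k(LK)^{Z_k},
\]
compatibly with the maps $\ev_j$. Here $Z_k=Z(P_{\bullet,k})$ is the set of
those $j\in\Z/p^k$ for which $(x_1x_2)^j=x_1^jx_2^j$ in $P_{2,k}$. If $q=2$
then $Z_k=\Z/p^k$.

If $q\ge3$, then the Heisenberg group over $\Z/p^k$ is a quotient of
$P_{2,k+1}$. In it
\[
(x_1x_2)^j=x_1^jx_2^j\,[x_2,x_1]^{j(j-1)/2},
\]
and the commutator has order $p^k$. Hence every $j\in Z_{k+1}$ is congruent to
$0$ or $1$ modulo $p^k$. The image of $Z_{k+1}$ in $Z_k$ is thus $\{0,1\}$, and
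the colimit is $LK\times LK$. \qed

\medskip

Equivalently, $\ev_1:b_q\to K$ is a $T(h)$--equivalence for all $q\ge3$. For
$G_d=\Sigma_d$ the target is the sphere spectrum. For $G_d=H\wr\Sigma_d$, with
$H$ a compact Lie group, it is $\Sigma^\infty BH_+$. For $G_d=GL_d(\F_\ell)$ it
is the algebraic K--theory of $\F_\ell$.

\section{The cases $U$, $O$ and $Sp$}

The $v_1$--periodic homotopy groups of an infinite loop space depend only on
the $T(1)$--localization of its spectrum. So Proposition \ref{loop} and Theorem
\ref{main} have the following consequence.

\begin{corollary}
Let $G$ be $U$, $O$ or $Sp$, and let $q\ge3$. Then the inclusion
$B(q,G)\to BG$ is an isomorphism on $v_1$--periodic homotopy groups at every
prime.
\end{corollary}

For the rest of this section $G_d=U(d)$, so that $K=ku$. The tensor product of
representations makes $K(\Gamma)$ a commutative $ku$--algebra \cite{La1}, and
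the $\ev_j$ are maps of $ku$--algebras. Gritschacher \cite{Gr} proved that the
one--dimensional representations induce an equivalence
$ku\wedge\C P^\infty_+\simeq K_2$. Hence $\pi_0K_2[\beta^{-1}]=K_0(\C P^\infty)$
is the ring of polynomials $f\in\Q[x]$ with $f(\Z)\subset\Z$, and the odd
groups vanish. The map $\ev_j$ is the pairing with the $j$--th power of the
tautological line bundle, which is $f\mapsto f(j)$.

\begin{theorem}
For the unitary groups and $3\le q\le\infty$,
\[
\pi_*K_q[\beta^{-1}]\cong
\{f\in\Q[x]~|~f(0),f(1)\in\Z\}\otimes\Z[\beta^{\pm1}],
\]
and the map from $\pi_*K_2[\beta^{-1}]$ is the evident inclusion. For a finite
pointed CW--complex $X$ there is an isomorphism
\[
\colim_{j}\,[\Sigma^{2j}X,B(q,U)]\cong
\tilde K^0(X)\oplus\big(\tilde K^0(X)\otimes x(x-1)\Q[x]\big),
\]
where the colimit is taken along multiplication by $\beta$.
\end{theorem}

\Proof For a $ku$--module $M$, the $T(1)$--localization is the $p$--completion
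of $M[\beta^{-1}]$. By Theorem \ref{main} the fiber $D$ of
\[
(\ev_0,\ev_1):K_q[\beta^{-1}]\to KU\times KU
\]
vanishes mod $p$ for every prime $p$, so it is a rational spectrum. It can
therefore be computed after rationalization. By Corollary \ref{reduction} the
map then becomes $\Q[x]\to\Q\times\Q$, $f\mapsto(f(0),f(1))$, in even degrees,
and the odd groups vanish. Thus $\pi_0D=x(x-1)\Q[x]$ and $\pi_1D=0$.

It follows that $\pi_1K_q[\beta^{-1}]=0$ and that $\pi_0K_q[\beta^{-1}]$ is an
extension of $\Z^2$ by $x(x-1)\Q[x]$. This group is torsion free, so it embeds
in $\Q[x]$, with the stated image. Finally, the cofiber sequence of
$KU$--modules $D\to b_q[\beta^{-1}]\to KU$ splits because $\pi_{-1}D=0$. The
last formula follows from this and Proposition \ref{loop}. \qed

\begin{example}\label{torsion}
The inclusion $B(3,U)\to BU$ is not a mod $2$ equivalence. Take $q=3$. In an
irreducible representation of $\Lambda_2$ of dimension $m$, the commutator
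$[x_1,x_2]$ acts by a root of unity of order $m$. For a representation $\rho$
of $\Lambda_2$, let $u(\rho)\in\F_2$ count the irreducible summands with
$m\equiv2\pmod4$. This is a locally constant function on
$\Hom(\Lambda_2,U(d))$, and we claim that it is a simplicial cocycle.

Consider an irreducible representation of $\Lambda_3$. Its scalar commutators
$c_{12},c_{13},c_{23}$ generate a cyclic group of order equal to its dimension
$m$. The four faces have commutators $c_{23}$, $c_{13}c_{23}$, $c_{12}c_{13}$
and $c_{12}$, and a face whose commutator has order $m'$ has $m/m'$ summands.
So $u$ vanishes on every face unless $m\equiv2\pmod4$. In that case it detects
the faces whose commutator has even order. The number of these is even, since
the product of the four commutators is a square.

The cocycle $u$ is nonzero on the quaternion pair in $U(2)$. Simplicial degree
zero is a point and degree one is connected, so $u$ gives a nonzero class in
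$H^2(B(3,U);\F_2)$. This class vanishes on $B_{com}U$, whereas $c_1$ does not.
\end{example}

\section{Representations of free pro--$p$ groups}

By Corollary \ref{reduction}, the unitary spectrum $K_\infty$ is built
$p$--adically from the representations of free pro--$p$ groups. Let $F$ be the
free group on two generators $a,b$, let $G$ be its pro--$p$ completion, and let
$R$ be the ring of continuous complex representations of $G$. We regard $\F_p$
as an $R$--algebra through the dimension, and write $J$ for the kernel of
$R\to\F_p$. Then
\[
\Tor_2^R(\F_p,\F_p)=\ker(J\otimes_RJ\to J).
\]
Carlsson's conjecture would imply that this group has dimension at most two. We
will find three independent classes in it. The third one is detected by an
invariant of paths of representations, which we construct first.

Call a subgroup of $F$ \textsl{open} if it contains a normal subgroup of $F$ of
$p$--power index. Call a finite--dimensional unitary representation of an open
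subgroup \textsl{admissible} if its restriction to some open subgroup is a sum
of characters; a character always means a one--dimensional representation. The
admissible representations of $F$ span a ring $\Ro$ of class functions which
contains $R$. Let $V=\Hom(F,\mu_p)\cong(\Z/p)^2$, and let $U\subset F$ be the
common kernel of these characters. The group $V$ acts on $\Ro$ by tensor
product.

An irreducible admissible representation of dimension greater than one is
induced from a normal subgroup of index $p$. To see this, restrict to an open
normal subgroup which acts by a sum of characters. If several characters occur,
use Clifford theory. If only one occurs, the image is a central extension of a
finite $p$--group, so it is nilpotent and the representation is monomial. In
both cases it is induced from a proper open subgroup, which lies in a normal
subgroup of index $p$. We draw two conclusions:
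\begin{itemize}
\item every irreducible admissible representation is induced from a character
of an open subgroup, and its dimension is a power of $p$;
\item an irreducible admissible representation of $F$ with trivial stabilizer
in $V$ is a character.
\end{itemize}

We say that an irreducible admissible representation of $F$ is of
\textsl{Heisenberg type} if it has dimension $p$ and is fixed by $V$. Let
$\nu:\Ro\to\F_p$ be the additive function which counts the summands of
Heisenberg type. It is $V$--invariant.

\begin{lemma}\label{fixed}
Let $W_t$, $0\le t\le1$, be a continuous family of admissible representations
of $F$ which are irreducible and fixed by $V$ for $0<t<1$. Then
$\nu(W_0)=\nu(W_1)$.
\end{lemma}

\Proof Let $W$ be admissible, irreducible and fixed by $V$. Then $\End_U(W)$
has dimension $p^2$. By Clifford theory, either $W|_U$ is a sum of $p^2$
distinct irreducibles and $W$ is induced from $U$, or $W|_U=p\tau$ with $\tau$
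irreducible and invariant under $F$.

In the second case choose unitary operators which implement the conjugations by
$a$ and $b$ on $\tau$. Since $F$ is free, they define a representation
$\tilde\tau$ of $F$. Its restriction to $U$ is $\tau$ twisted by a character.
So $\tilde\tau$ is admissible and irreducible on $U$. It cannot be induced from
a normal subgroup of index $p$, as these all contain $U$. Hence $\dim\tau=1$.
We conclude that either $W$ is of Heisenberg type and $W|_U$ is $p$ times a
character, or $\dim W>p$ and $W$ is induced from $U$.

Suppose that the family has dimension $p$. Then $W_0$ and $W_1$ are fixed by
$V$, so they contain no character, because the orbit of a character has $p^2$
elements. Hence both are of Heisenberg type.

Suppose that the dimension is larger. The representations of a given dimension
which are induced from $U$ form a compact set, so $W_0$ and $W_1$ are induced
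from $U$. By Frobenius reciprocity, each representation of Heisenberg type
occurs in them with multiplicity divisible by $p$. \qed

\medskip

Let $D$ be a compact convex polytope. An \textsl{affine family} on $D$ is a
function $D\to\Ro$ of the form
\[
t\mapsto\Ind_H^F(\tau\otimes e^{i\xi(t)}),
\]
where $H$ is open, $\tau$ is admissible and $\xi:D\to\Hom(H,\R)$ is an affine
map. Let $\Ro(D)$ be the group of functions generated by the affine families.
It is stable under $V$ and under affine changes of parameter, and by Mackey's
formula it is a ring.

\begin{lemma}\label{subdivide}
Given $f\in\Ro(D)$, there is a subdivision of $D$ into convex polytopes with
the following property. On each piece, $f$ is an integer combination of a
$V$--stable finite set of affine families $w_i$. For $t$ in the interior of the
piece the $w_i(t)$ are irreducible and pairwise distinct, and their stabilizers
in $V$ do not depend on $t$.
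\end{lemma}

\Proof Choose an open normal subgroup $N\subset U$ which acts diagonally, in a
basis independent of $t$, in all the families that make up $f$. The diagonal
entries are finitely many affine maps $\chi_j$ from $D$ to the torus
$\Hom(N,S^1)$, and they are permuted by $F$. The locus where two of them agree
is a finite union of affine slices of $D$. Subdivide $D$ so that on the
interior of each piece any two of the $\chi_j$ agree either everywhere or
nowhere.

Fix a piece, an interior point $t_0$ and one of these maps $\chi$. The
stabilizer $S\subset F$ of $\chi(t)$ is constant on the interior. So
$\chi(t)=\chi(t_0)e^{i\eta(t)}$, where $\eta$ is an affine map to
$\Hom(N,\R)^S=\Hom(S,\R)$. By Clifford theory, for $t$ in the interior the
irreducible representations of $F$ which contain $\chi(t)$ are
\[
\Ind_S^F(\sigma\otimes e^{i\eta(t)}),
\]
where $\sigma$ runs through the finitely many irreducible representations of
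$S$ that contain $\chi(t_0)$, and these are distinct. As $V$ is trivial on $N$,
it acts by permuting the $\sigma$.

The multiplicity of such a representation in one of the given families is
computed from its $\chi(t)$--eigenspace by an inner product over the finite
group $S/N$. It is continuous on the interior and hence constant. The resulting
identity of class functions extends to the boundary by continuity. \qed

\medskip

Fix a subgroup $C\subset V$ of order $p$. We call the elements $c$ of
$\Ro([0,1])$ \textsl{paths}, and write $\partial c=c(1)-c(0)$. Subdivide
$[0,1]$ as in Lemma \ref{subdivide}, and write $c=\sum m_iw_i$ on each
subinterval $[s,t]$. Define
\[
\varphi(c)=\sum_{[s,t]}\ \sum_{\operatorname{Stab}(w_i)=C}
m_i\big(\nu(w_i(t))-\nu(w_i(s))\big)\ \in\F_p ,
\]
where the inner sum runs over the families whose stabilizer on $(s,t)$ is
exactly $C$. The $w_i$ with $m_i\ne0$ are determined by $c$ and the
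subinterval, and the sum telescopes under refinement. So $\varphi$ is well
defined. It is additive in $c$ and under subdivision of the interval, and it
changes sign when the interval is reversed.

\begin{proposition}\label{phi}
The function $\varphi$ has the following properties.
\begin{enumerate}
\item[(a)] If $c$ is fixed by $C$, then $\varphi(c)=\nu(\partial c)$.
\item[(b)] If $c$ is fixed by a subgroup $C'\ne C$ of order $p$, then
$\varphi(c)=0$.
\item[(c)] If $c$ takes values in the span of the characters, then
$\varphi(c)=0$.
\item[(d)] For any two paths, $\varphi(\partial c\cdot c')=
\varphi(c\cdot\partial c')$.
\end{enumerate}
\end{proposition}

\Proof For (a), note that $\nu(\partial c)$ is given by the same sum as
$\varphi(c)$, taken over all the $w_i$. The families with stabilizer $V$
contribute zero by Lemma \ref{fixed}. Those whose stabilizer does not contain
$C$ occur in free $C$--orbits, so they contribute a multiple of $p$. For (b),
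the group $C'$ acts freely on the families with stabilizer $C$. Part (c) is
clear, since characters have trivial stabilizer.

For (d) it suffices to show that $\varphi$ vanishes on the oriented boundary of
any $f\in\Ro([0,1]^2)$, and to apply this to $f(s,t)=c(s)c'(t)$. By Lemma
\ref{subdivide} and additivity we may replace the square by a polygon, and
assume that $f$ is a single affine family which is irreducible with constant
stabilizer on the interior. The stabilizer fixes $f$ on the boundary as well.
If it contains $C$, then by (a) the contributions of the edges telescope to
zero. If it is another subgroup of order $p$, apply (b). If it is trivial, then
$f$ is a family of characters and (c) applies. \qed

\begin{theorem}\label{tor}
The $\F_p$--vector space $\Tor_2^R(\F_p,\F_p)$ has dimension at least three.
\end{theorem}

\Proof For each $x\in R$ there is a path $\pi_x$ with $\partial\pi_x=x-\dim x$.
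Indeed, suppose that $x=\Ind_H^F\psi$ for a character $\psi$. Since $H$ is
free, $\psi=e^{i\xi}$ for some $\xi\in\Hom(H,\R)$, and this gives a path from
$\Ind_H^F1$ to $x$. If $H\ne F$, then $H$ is normal of index $p$ in an open
subgroup $H^+$, and $\Ind_H^F1$ is a sum of representations induced from
characters of $H^+$. Now use induction on the index. If $x$ lies in the subring
$R_0\subset R$ spanned by the characters, we can take $\pi_x$ to be a path of
characters.

For $x,y\in J$ define
\[
\Phi(x,y)=\varphi(\pi_x\cdot y).
\]
If $z$ is a path with $\partial z=0$, then (d) gives
$\varphi(zy)=\dim y\cdot\varphi(z)+\varphi(\partial z\cdot\pi_y)=0$. So $\Phi$
does not depend on the choice of $\pi_x$, and it is bilinear. For $r\in R$ we
may choose $\pi_{xr}=\pi_xr+\dim x\cdot\pi_r$, which shows that
$\Phi(xr,y)=\Phi(x,ry)$. Thus $\Phi$ is a homomorphism $J\otimes_RJ\to\F_p$. By
(c) it vanishes on $J_0\otimes J_0$, where $J_0=J\cap R_0$.

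Let $\chi_a\in V$ be given by $\chi_a(a)=e^{2\pi i/p}$ and $\chi_a(b)=1$, and
define $\chi_b$ similarly. The elements
\[
\eta_g=(\chi_g-1)\otimes(1+\chi_g+\cdots+\chi_g^{p-1}),\qquad g\in\{a,b\},
\]
lie in $\Tor_2^R(\F_p,\F_p)$ and are killed by $\Phi$. To see that they are
independent, write $\det x(g)=e^{2\pi i\theta_g(x)}$ with
$\theta_g(x)\in\R/\Z$. Then $\theta_g$ is a derivation, so
\[
x\otimes y\mapsto\dim y\cdot\theta_g(x)+\dim x\cdot\theta_g(y)
\]
is a well defined homomorphism $J\otimes_RJ\to\R/p\Z$. It takes $\eta_g$ to $1$
and the other element to $0$. It remains to find a class on which $\Phi$ is
nonzero.

Let $H$ be the kernel of $C$, and let $R_H$ be the representation ring of its
closure in $G$. We claim that $\psi-1\in J\cdot R_H$ for every character
$\psi\in R_H$. Since $H$ is free, $\psi=\omega^p$ for some character
$\omega\in R_H$. Let $Y=\Ind_H^F\omega$. As $\omega$ is a summand of $Y|_H$, we
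have
\[
\sum_{i=0}^p(-1)^i\,\lambda^i(Y)|_H\cdot\omega^{p-i}=0 .
\]
Modulo $J$ the exterior power $\lambda^i(Y)$ is equal to $\binom pi$. Hence
$(\omega-1)^p\in J\cdot R_H$, and $(\omega-1)^p\equiv\psi-1$ modulo $p$. This
proves the claim.

Let $W\in R$ be the $p$--dimensional representation in which $a$ acts by the
diagonal matrix of the $p$--th roots of unity and $b$ acts by a cyclic
permutation. It is of Heisenberg type. Being fixed by $C$, it has the form
$\Ind_H^F\psi$. Write $\psi-1=\sum x_iy_i$ with $x_i\in J$ and $y_i\in R_H$,
and put
\[
\xi_C=\sum_ix_i\otimes\Ind_H^Fy_i\in J\otimes_RJ .
\]
Its image in $J$ is $W-\Ind_H^F1$. The path
$c=\sum\pi_{x_i}\cdot\Ind_H^Fy_i$ is fixed by $C$, so (a) gives
\[
\Phi(\xi_C)=\nu(\partial c)=\nu(W-\Ind_H^F1)=1 .
\]
Now repeat the construction of $\xi_C$ with a second subgroup $C'\subset V$ of
order $p$, with kernel $H'$, keeping $\Phi$ unchanged. We obtain $\xi_{C'}$
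with image $W-\Ind_{H'}^F1$, and $\Phi(\xi_{C'})=0$ by (b).

Every character $\chi\in R_0$ is a $p$--th power, so $\chi-1\in J_0^2$.
Therefore $\Ind_H^F1-\Ind_{H'}^F1$ is the image of some
$\xi_0\in J_0\otimes J_0$. The element $\xi_C-\xi_{C'}+\xi_0$ maps to zero in
$J$, and $\Phi$ takes the value $1$ on it. \qed

\medskip

We recall the form of the conjecture. Let $E\supset\C$ be a field, and let
$\mathcal K=K(\Rep_\C G_E)$ be the algebraic K--theory of the continuous
finite--dimensional complex representations of its absolute Galois group. It is
a connective commutative ring spectrum, and the dimension gives a map
$\mathcal K\to H\F_p$. The derived completion \cite{Ca1} is
\[
\mathcal K^\wedge=\Tot\big(H\F_p^{\wedge_{\mathcal K}(\bullet+1)}\big).
\]
The assembly map $\mathcal K\to K(E)$ is given by Galois descent. It induces a
map of commutative ring spectra $\mathcal K^\wedge\to K(E)^\wedge_p$, and the
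conjecture asserts that this is an equivalence.

\begin{theorem}
For every prime $p$ there is a field $E\supset\C$, whose absolute Galois group
is free pro--$p$ of rank two, such that $\mathcal K^\wedge\to K(E)^\wedge_p$ is
not an equivalence.
\end{theorem}

\Proof The coverings of the line with three punctures give a surjection from
the absolute Galois group of $\C(t)$ onto $G$. It has a section, since $G$ is a
projective profinite group. Let $E$ be the fixed field of the image of a
section. Then $G_E=G$, and Kummer theory gives $E^\times/p\cong\F_p^2$.

For a connective commutative ring spectrum $A$ over $H\F_p$, let $T(A)$ denote
$\pi_2(H\F_p\wedge_AH\F_p)$. Consider the K\"unneth spectral sequence with
$E^2_{s,t}=\Tor^{\pi_*A}_{s,t}(\F_p,\F_p)$. Since $E^2_{0,t}=0$ for $t>0$,
the group $T(A)$ maps onto $E^2_{2,0}=\Tor_2^{\pi_0A}(\F_p,\F_p)$, and the
kernel is a quotient of $E^2_{1,1}$. For $A=\mathcal K$ we have $\pi_0A=R$, so
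$\dim T(\mathcal K)\ge3$ by Theorem \ref{tor}. For $A=K(E)^\wedge_p$ we have
$\pi_0A=\Z_p$. Thus $E^2_{2,0}=0$ and $E^2_{1,1}=E^\times/p$, which gives
$\dim T(A)\le2$.

The two cofaces $H\F_p\to H\F_p\wedge_{\mathcal K}H\F_p$ agree on
$\mathcal K^\wedge$. They define a map
\[
H\F_p\wedge_{\mathcal K^\wedge}H\F_p\to H\F_p\wedge_{\mathcal K}H\F_p ,
\]
which is left inverse to the one induced by $\mathcal K\to\mathcal K^\wedge$.
If $\mathcal K^\wedge$ were equivalent to $K(E)^\wedge_p$, then $T(\mathcal K)$
would be a retract of a vector space of dimension at most two. This is a
contradiction. \qed

\begin{remark}
The class found in Theorem \ref{tor} lies in a single simplicial degree, and we
do not know whether it survives geometric realization. Whether
$\bigcup_qB(q,U)\to BU$ is a mod $p$ equivalence therefore remains open. By
Theorem \ref{main}, the mod $p$ homotopy of its fiber is $\beta$--power
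torsion.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACT} A. Adem, F. Cohen and E. Torres--Giese, Commuting elements,
simplicial spaces and filtrations of classifying spaces, Math. Proc. Cambridge
Philos. Soc. 152 (2012).

\bibitem{AG} A. Adem and J. M. G\'omez, A classifying space for commutativity
in Lie groups, Algebr. Geom. Topol. 15 (2015).

\bibitem{AGLT} A. Adem, J. M. G\'omez, J. Lind and U. Tillmann, Infinite loop
spaces and nilpotent K--theory, Algebr. Geom. Topol. 17 (2017).

\bibitem{BCSY} T. Barthel, S. Carmeli, T. Schlank and L. Yanovski, The
chromatic Fourier transform, Forum Math. Pi 12 (2024).

\bibitem{BGS} C. Barwick, S. Glasman and J. Shah, Spectral Mackey functors and
equivariant algebraic K--theory, II, Tunis. J. Math. 2 (2020).

\bibitem{Br} G. Bredon, Introduction to compact transformation groups, Academic
Press, 1972.

\bibitem{Ca1} G. Carlsson, Derived completions in stable homotopy theory,
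J. Pure Appl. Algebra 212 (2008).

\bibitem{Ca2} G. Carlsson, Derived representation theory and the algebraic
K--theory of fields, J. Topol. 4 (2011).

\bibitem{CJ} G. Carlsson and R. Joshua, Galois descent for completed algebraic
K--theory, preprint.

\bibitem{vdD} L. van den Dries, Tame topology and o--minimal structures,
Cambridge University Press, 1998.

\bibitem{Gr} S. Gritschacher, The spectrum for commutative complex K--theory,
Algebr. Geom. Topol. 18 (2018).

\bibitem{GH} S. Gritschacher and M. Hausmann, Commuting matrices and Atiyah's
Real K--theory, J. Topol. 12 (2019).

\bibitem{GM} B. Guillou and J. P. May, Equivariant iterated loop space theory
and permutative $G$--categories, Algebr. Geom. Topol. 17 (2017).

\bibitem{HL} M. Hopkins and J. Lurie, Ambidexterity in $K(n)$--local stable
homotopy theory, preprint, 2013.

\bibitem{Ku} N. Kuhn, Tate cohomology and periodic localization of polynomial
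functors, Invent. Math. 157 (2004).

\bibitem{La1} T. Lawson, The product formula in unitary deformation K--theory,
K--Theory 37 (2006).

\bibitem{La2} T. Lawson, Completed representation ring spectra of nilpotent
groups, Algebr. Geom. Topol. 6 (2006).

\bibitem{OW} C. Okay and B. Williams, On the mod--$\ell$ homology of the
classifying space for commutativity, Algebr. Geom. Topol. 20 (2020).

\bibitem{Pa} R. Palais, The classification of $G$--spaces, Mem. Amer. Math.
Soc. 36 (1960).

\bibitem{RW} O. Randal--Williams, `Group--completion', local coefficient
systems and perfection, Q. J. Math. 64 (2013).

\bibitem{Sh} K. Shimakawa, Infinite loop $G$--spaces associated to monoidal
$G$--graded categories, Publ. Res. Inst. Math. Sci. 25 (1989).

\bibitem{Vi} B. Villarreal, Cosimplicial groups and spaces of homomorphisms,
Algebr. Geom. Topol. 17 (2017).

\end{thebibliography}

\end{document}
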